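\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\ind}{{\mathbf 1}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ev}{{\mathcal E}}
\newcommand{\dof}{\bf}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcounter{mycount}
\newenvironment{mylist}{\begin{list}{{\rm (\roman{mycount})}}%
{\usecounter{mycount}\itemsep 0pt}}{\end{list}}

\title{Long Edges in the Stable Marriage}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Match two independent Poisson processes in $\R^d$ by the Gale-Shapley stable marriage, and let $X$ be the distance from a typical point to its partner. Holroyd, Pemantle, Peres and Schramm conjectured that $X$ has a finite $\beta$th moment exactly when $\beta<d/2$. For $d\geq 3$ they showed that the $d$th moment is infinite. We prove the conjecture in every dimension, in the sharp form $\P(X>r)\asymp r^{-d/2}$, when distances are perceived with arbitrarily small independent multiplicative noise of logit type. The critical exponent is also $d/2$ when distances are rounded to powers of $1+\epsilon$ and ties are broken at random. For exact distances the conjecture remains open in $d\geq3$, but we improve the lower bound in every such dimension: the critical exponent is strictly less than $d$, and in $\R^3$ it is at most $9/4$.
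\end{abstract}

\section{Introduction}

Let $\Pi$ be either a Poisson process of intensity $2$ in $\R^d$ (the {\dof Poisson case}), or the lattice $\Z^d$ shifted by a uniform vector in $[0,1)^d$ (the {\dof lattice case}). Color its points red or blue by independent fair coins. In the Poisson case the two colors form independent Poisson processes of intensity $1$.

Give each unordered pair of points a {\dof cost} $C_{xy}$. For a partial matching $M$ of red points to blue points, write $M(x)$ for the partner of $x$ and $T(x)$ for the cost of its edge, with $T(x)=\infty$ if $x$ is unmatched. Following Gale and Shapley \cite{gs}, call $M$ {\dof stable} if no red $x$ and blue $y$ satisfy
$$C_{xy}<\min\{T(x),T(y)\}.$$
For the costs considered here there is almost surely a unique stable matching, and it is perfect. Under the Palm measure $\P^*$, let $X$ be the distance from the typical point to its partner, and let $T$ be the cost of its edge.

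Holroyd, Pemantle, Peres and Schramm \cite{hpps} studied the {\dof Euclidean} costs $C_{xy}=|x-y|$ in the Poisson case. They proved that $\E^*X^{d/2}=\infty$ for $d\le2$, that $\E^*X^d=\infty$ for all $d$, and that $\P^*(X>r)\le Cr^{-s}$ for some $s=s(d)\le 1/2$. We know of no later improvement of these bounds. They conjectured that
\begin{equation}\label{conj}
\E^*X^\beta<\infty\quad\text{if and only if}\quad\beta<d/2 .
\end{equation}

The ``if'' half of \eqref{conj} follows from a short variance estimate (see the remark after Lemma \ref{var}). Our subject is the other half. For $d\le2$, every invariant matching has long edges. For $d\geq3$ there are invariant matchings with exponential tails \cite{hpps}, so long edges must be produced by stability itself.

\paragraph{Noisy preferences.}
Let $(E_{xy})$ be independent exponential variables of mean $1$, indexed by the unordered pairs and independent of the colors. For $p>d$, the {\dof $p$-noisy} costs are
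$$C_{xy}=|x-y|^pE_{xy}.$$
Thus each distance is perceived with a factor $E_{xy}^{1/p}$, which tends to $1$ as $p\to\infty$. This is the logit model of choice: $x$ prefers $y$ to $z$ with odds $(|x-z|/|x-y|)^p$. Our first result proves \eqref{conj} whenever the noise is small, and locates the noise level at which it fails.

\begin{thm}[noisy preferences]\label{noisy}
Let $d\geq1$, and take $p$-noisy costs in the Poisson or lattice case. The following hold for $r,t\geq1$, with constants depending on $d$ and $p$.
\begin{mylist}
\item If $p>3d/2$ then
$$\P^*(X>r)\asymp r^{-d/2}\quad\text{and}\quad\P^*(T>t)\asymp t^{-d/(2p-d)}.$$
\item If $d<p<3d/2$ then $\P^*(X>r)\asymp r^{d-p}$.
\end{mylist}
\end{thm}

Here $\P^*(T>t)$ is also the fraction of particles left at time $t$ when immobile red and blue particles annihilate in pairs at rate $|x-y|^{-p}$. Its exponent was predicted in the physics literature; see \cite{lskb}.

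\paragraph{Rounded distances.}
We can also treat bounded errors. Fix a norm $\|\cdot\|$ and radii $0<r_1<r_2<\cdots\to\infty$ with $r_{k+1}/r_k$ bounded. The {\dof level} of a pair $xy$ is the least $k$ with $\|x-y\|\le r_k$, and its {\dof rounded} cost is $k-e^{-E_{xy}}$. So lower levels are preferred, and ties are broken at random.

\begin{thm}[rounded distances]\label{round}
Let $d\geq2$, and take rounded costs in the Poisson or lattice case. Suppose that $\#\{k:r_k\le r\}\le r^{a+o(1)}$ as $r\to\infty$. Then $\P^*(X>r)\le Cr^{-d/2}$, and
$$\E^*X^\beta=\infty\quad\text{for all }\beta>\tfrac d2+a\big(\tfrac d2-1\big).$$
\end{thm}

Rounding to powers of $1+\epsilon$ gives $a=0$, so the critical exponent is $d/2$. For coin flips on $\Z^d$ with the graph distance no rounding is needed, since we may take $r_k=k$. With random tie-breaking, the exponent $d$ obtained in \cite{hpps} for that model therefore improves to $d-1$.

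\paragraph{Exact distances.}
The constants in Theorem \ref{noisy} depend on $p$, and we cannot pass to the limit $p\to\infty$. In particular we do not prove \eqref{conj} for Euclidean costs in $d\geq3$. By a different argument we obtain the following.

\begin{thm}[Euclidean stable marriage]\label{exact}
Take Euclidean costs in the Poisson case.
\begin{mylist}
\item For each $d\geq3$ there is $c=c(d)>0$ such that $\E^*X^{d-c}=\infty$.
\item In $d=3$ we have $\E^*X^\beta=\infty$ for all $\beta>9/4$.
\end{mylist}
\end{thm}

The one-color stable matching has critical exponent exactly $d$ \cite{hpps}. So the two-color tail is heavier by a power, in every dimension.

The three proofs start in the same way. Recolor about $R^{d/2}$ random blue points in a ball of radius $R$. This changes the law of the configuration by only a bounded amount. Each recolored point starts a cascade of divorces along paths of increasing cost. If the cascades stay near the ball while the edges they involve are much shorter than $R$, then the surplus of red points must be removed by edges of length of order $R$. This gives the exponent $d/2$. The danger is that a cascade runs through many near-ties, and so carries the surplus far away along short edges. With noise, an entropy inequality (Lemma \ref{rematch}) shows that a cascade takes few steps each time the cost doubles. Without noise, we bound the number of near-ties using the Harris inequality, at the price of a worse exponent.

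\subsubsection*{Summary}

The table gives the bounds on $\beta_c:=\sup\{\beta:\E^*X^\beta<\infty\}$ for $d\geq3$.

\begin{center}
\begin{tabular}{|l|c|c|}
\hline
{\bf Preferences} & From \cite{hpps} & This paper\\
\hline\hline
$p$-noisy, $p>3d/2$ & & $\beta_c=d/2$\\
Rounded to powers of $1+\epsilon$ & & $\beta_c=d/2$\\
\hline
Graph distance on $\Z^d$, random ties & $\beta_c\le d$ & $d/2\le\beta_c\le d-1$\\
\hline
Euclidean, $d=3$ & $0.449\le\beta_c\le3$ & $3/2\le\beta_c\le9/4$\\
Euclidean, $d\geq4$ & $s(d)\le\beta_c\le d$ & $d/2\le\beta_c<d$\\
\hline
\end{tabular}
\end{center}

\subsubsection*{Related work}

The segregation heuristic behind the exponent $d/2$ is familiar from two-type annihilation \cite{tw,bl}, as is the device of following the discrepancy caused by one extra particle. Uniqueness and monotonicity of the stable matching are in \cite{hpps}; see \cite{hmp} for general costs and \cite{hjw} for the wider family of minimal matchings. Lower bounds by a small change of measure are classical; compare \cite{hl,ch}. Lemma \ref{rematch} builds on an observation from the analysis of random greedy algorithms \cite{bfs,fn}: a vertex with many available neighbors is unlikely to stay unmatched.

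\section{Preliminaries}

\subsubsection*{Some notation}

Write $B_R$ for the ball of radius $R$ about $0$, and $\lambda$ for the intensity of $\Pi$. The expected number of points in a set $A$ whose edge has a given translation-invariant property is $\lambda\vol(A)$ times the $\P^*$-probability of that property. Constants $c,C\in(0,\infty)$ may change from line to line. They never depend on $r$, $R$ or $t$.

\subsubsection*{Stable matching}

A {\dof coloring} of a countable set $V$ is a map $\chi:V\to\{1,0,-1\}$, whose values mean red, absent and blue. We think of cost as time. A point {\dof survives} at time $t$ if it is present and $T(x)>t$. Put $\chi_t(x):=\chi(x)\ind[T(x)>t]$, and let $S_t(A)$ be the number of survivors in $A$. Given a second coloring $\chi'$, primes denote the corresponding objects, and the edges of $M\triangle M'$ are called {\dof changed}.

Call the costs {\dof admissible} if the finite ones are distinct and, for each $x$ and $t$, only finitely many self-avoiding paths from $x$ have monotone costs that are all at most $t$. Pairs of infinite cost are never matched. In each of our models, the expected number $\nu(t)$ of points joined to a typical point at cost at most $t$ is finite and continuous in $t$. The expected number of such monotone paths with $k$ edges is at most $2\nu(t)^k/k!$, so the costs are almost surely admissible.

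\begin{lemma}[Stable matchings]\label{basic}
Suppose that the costs are admissible.
\begin{mylist}
\item There is a unique stable matching $M$. A red-blue pair of finite cost belongs to $M$ if and only if it meets no cheaper edge of $M$.
\item A changed edge either contains a point where $\chi\neq\chi'$, or meets a cheaper edge of the other matching. Hence it is the last edge of a path of changed edges with increasing costs, in which the first edge, and no other, contains such a point.
\item Deleting a point $x$ does not affect the edges of cost less than $T(x)$. Let $\tau_y$ be the value of $T(y)$ after this deletion, with $\tau_y:=0$ unless $y$ has the color opposite to $x$. Then the partner of $x$ is the point $y$ that minimizes $C_{xy}$ subject to $C_{xy}<\tau_y$.
\item If $\chi\le\chi'$ and $\sum(\chi'-\chi)=n<\infty$, then $\chi_t\le\chi'_t$ and $\sum(\chi_t'-\chi_t)=n$ for all $t<\infty$.
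\end{mylist}
\end{lemma}

\begin{proof}
The rule in (i) is a restatement of stability. An infinite sequence of pairs, each meeting and cheaper than the previous one, would give an infinite decreasing path after erasing loops. So the rule determines $M$ by well-founded induction. The first sentence of (ii) follows from the rule. The second follows by iteration, since $M\triangle M'$ has maximum degree $2$.

If the colorings differ only by the presence of $x$, then by (ii) the changed edges form a single increasing path, which starts with the edge of $x$. This and the rule give (iii). The edges of cost at most $t$ form a finite initial segment of the path. By the parity of its length, its far end is either an extra survivor of the color of $x$, or a missing survivor of the other color. This proves (iv) for $n=1$, and the general case follows by induction.
\end{proof}

In particular, when $\chi\le\chi'$ we have $T\le T'$ at points that are red in both colorings, and $T\geq T'$ at points that are blue in both.

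\begin{lemma}[Fluctuations]\label{var}
In each of our models, for every $t$ and every bounded Borel set $A$,
$$\E\Big(\sum_{x\in \Pi\cap A}\chi_t(x)\Big)^2\le\lambda\vol(A).$$
\end{lemma}

\begin{proof}
Condition on $\Pi$ and the costs. The sum has mean zero, by exchanging the colors. Changing $z$ from blue to red increases $\chi_t$ by a non-negative measure $\Delta_z$ of total mass $2$, by Lemma \ref{basic}(iv). The Efron-Stein inequality bounds the required expectation by
$$\tfrac14\,\E\sum_z\Delta_z(A)^2\le\tfrac12\,\E\sum_z\Delta_z(A).$$
The last expected sum is $2\lambda\vol(A)$, by the mass transport principle \cite[Lemma 8]{hpps}.
\end{proof}

\paragraph{Remark.}
For Euclidean costs, the survivors at time $r$ in a cube $Q$ of diameter $r$ all have the same color. Hence $\lambda\vol(Q)\P^*(X>r)\le(\lambda\vol Q)^{1/2}$, that is, $\P^*(X>r)\le Cr^{-d/2}$.

\subsubsection*{Recoloring}

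The following construction is used in all the lower bounds. Let $R\geq1$ and $\theta:=R^{-d/2}$. Obtain $\chi'$ from $\chi$ by turning each blue point of $B_R$ red, independently with probability $\theta$. The costs are not changed. Let $N$ be the number of recolored points, and $\bar N:=\E N=cR^{d/2}$. Then $N/\bar N\to1$ in probability as $R\to\infty$.

Let $\phi(x):=\min\{1,(2-|x|/R)^+\}$, and give an edge $xy$ the {\dof weight} $|\phi(x)-\phi(y)|$. The weight is at most $\min\{1,|x-y|/R\}$, and it vanishes unless an endpoint lies in $B_{2R}$. Let $\Phi_t$ be the total weight of the changed edges of cost at most $t$. Let $W_r$ be the total weight of the edges of $M$ of length greater than $r$, so that
\begin{equation}\label{W}
\E W_r\le CR^{d-1}\,\E^*[X;X>r].
\end{equation}

\begin{lemma}[Recoloring]\label{recol}
Let $Z\geq0$ be a function of the points, colors and costs, and let $Z'$ be its value after recoloring.
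\begin{mylist}
\item $\P(Z'\geq u)\le C\,\P(Z\geq u)^{1/2}$. In particular, if $\P(Z+Z'\geq\bar N/2)\geq1/2$ then $\E Z\geq c\bar N$.
\item $2N\le S_t(B_{2R})+S'_t(B_{2R})+\Phi_t$ for all $t$.
\item Suppose that $M$ is almost surely perfect. Suppose also that, for some $r=r(R)$, the changed edges of length at most $r$ have total weight $o(\bar N)$ in probability. Then $\E^*[X;X>r]\geq cR^{1-d/2}$ for large $R$.
\end{mylist}
\end{lemma}

\begin{proof}
The density of the recolored law is $\prod_{x\in\Pi\cap B_R}(1+\theta\chi(x))$. Its second moment is $\E(1+\theta^2)^{\#(\Pi\cap B_R)}\le C$, so (i) follows from the Cauchy-Schwarz inequality.

The difference $\sum\phi\chi-\sum\phi\chi_t$ is the sum of $\phi(x)-\phi(y)$ over the edges $xy\in M$ of cost at most $t$, where $x$ is the red end. Subtract this identity from the one for $\chi'$. The common edges cancel, and $\sum\phi\chi'-\sum\phi\chi=2N$. This gives (ii).

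For (iii), $M'$ is also perfect, by (i). Letting $t\to\infty$ in (ii) gives $2N\le o(\bar N)+W_r+W'_r$. Now apply (i) and \eqref{W}.
\end{proof}

\section{Noisy preferences}

In this section we prove Theorem \ref{noisy}. We begin with a general setting. Fix a countable set $V$ and symmetric rates $K_{xy}\geq0$ with $\sum_yK_{xy}<\infty$ for each $x$. Suppose that the costs $C_{xy}=E_{xy}/K_{xy}$ are almost surely admissible.

Fix a coloring and a point $x$ that is present, and condition on the costs of the pairs not containing $x$. This determines the times $\tau_y$ of Lemma \ref{basic}(iii). Put
$$H_t:=\sum_yK_{xy}\ind[\tau_y>t],\qquad v_t:=\exp\Big(-\int_0^tH_s\,ds\Big).$$
By that lemma, $v_t$ is the conditional probability that $T(x)>t$, and $x$ is matched to $y$ at time $t$ with conditional density $K_{xy}\ind[\tau_y>t]v_t$. On the event $T(x)>t$, a point $y$ of the opposite color has $\tau_y>t$ if and only if it survives. Hence, for $h\geq0$,
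\begin{equation}\label{rate}
\E\sum_{xy\in M}h(x,y,C_{xy})=\int_0^\infty\E\sum_{x,y}h(x,y,t)K_{xy}\ind[T(x),T(y)>t]\,dt,
\end{equation}
where $x$ is red and $y$ is blue in both sums.

The next lemma is the key estimate. It involves the number of survivors only through a logarithm, and it does not involve the rates at all.

\begin{lemma}[Rematching]\label{rematch}
In the above setting, fix colorings $\chi\le\chi'$ with $\sum(\chi'-\chi)=n<\infty$. Let $B\subseteq V$ be finite, let $0<a<b$, and put $S:=\E S_{a/2}(B)$. The expected number of changed edges that lie in $B$ and have cost in $(a,b]$ is at most
$$n+2n\log\Big(\frac ba\Big)\log\Big(e+\frac{eS}n\Big).$$
\end{lemma}

\begin{proof}
At most $n$ changed edges contain a point where $\chi\ne\chi'$. For a point with $\chi(x)=\chi'(x)\neq0$, let $\underline T(x)$ and $\overline T(x)$ be the smaller and the larger of $T(x)$ and $T'(x)$. By Lemma \ref{basic}(ii), every other changed edge has such an endpoint $x$ with $\underline T(x)<\overline T(x)$, and its cost is $\overline T(x)$. So it suffices to count these points.

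Fix such an $x$, and condition as above. By Lemma \ref{basic}(iv), the times $(\tau_y)$ for the two colorings are ordered, in the same direction for all $y$. Let $H_t,v_t$ be defined from the smaller times, which determine $\overline T(x)$. Let $u_t\le v_t$ be the survival probability defined from the larger times. Then
$$w_t:=v_t-u_t$$
is the conditional probability that $\underline T(x)\le t<\overline T(x)$.

The event $\underline T(x)<\overline T(x)=t$ requires that $C_{xy}=t$ for some $y$ counted in $H_t$, and that no earlier pair is accepted under the smaller times, while some earlier pair is accepted under the larger times. By independence of the costs $C_{xy}$, its conditional density is $H_tw_t$.

Since $H_t$ is non-increasing and $w_t\le v_t$,
$$H_t\le\frac2t\int_{t/2}^tH_s\,ds=\frac2t\log\frac{v_{t/2}}{v_t}\le\frac2t\log\frac{v_{t/2}}{w_t}.$$
Let $\bar w$ and $\bar v$ be the sums of $\E w_t$ and $\E v_{t/2}$ over these points $x\in B$. By Lemma \ref{basic}(iv), $\bar w\le n$ and $\bar v\le S+n$ for $t\geq a$. The function $w\log(v/w)$ is concave and homogeneous, so Jensen's inequality gives
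$$\sum_x\E[H_tw_t]\le\frac2t\,\bar w\log\frac{\bar v}{\bar w}\le\frac2t\,\bar w\log\frac{e(S+n)}{\bar w}\le\frac{2n}t\log\frac{e(S+n)}n.$$
Integrate over $t\in(a,b]$.
\end{proof}

The bound in Lemma \ref{rematch} is jointly concave in $(n,S)$. When $n$ and $S$ are random, we may therefore replace them by their expectations.

Now take $K_{xy}=|x-y|^{-p}$, and put
$$t_r:=r^{p-d/2},\qquad\mu:=d/(2p-d),$$
so that $t_r^\mu=r^{d/2}$. Note that $2\mu<1$ exactly when $p>3d/2$.

\begin{lemma}[Lengths and times]\label{times}
For $p$-noisy costs with $p>d$,
\begin{align}
\P^*(T>t)&\le Ct^{-\mu}&&(t>0),\label{late}\\
\P^*(X\le\ell,\,T>t_r)&\le Cr^{-d/2}(\ell/r)^{p-d}&&(\ell,r>0),\label{short}\\
\P^*(X>\ell,\,T\le t_r)&\le C\ell^{d-p}\int_0^{t_r}(1+t)^{-2\mu}\,dt&&(\ell\geq r\geq1).\label{long}
\end{align}
If $p>3d/2$, the right side of \eqref{long} is at most $Cr^{-d/2}(r/\ell)^{p-d}$.
\end{lemma}

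\begin{proof}
Let $Q$ be a cube of side $r$, and let $m_t$ be the smaller of the numbers of red and of blue survivors in $Q$. It is non-increasing, and it drops by one whenever an edge is formed inside $Q$. All pairs in $Q$ have rate at least $\kappa:=(r\sqrt d)^{-p}$, so \eqref{rate} gives
$$\E m_s-\E m_t\geq\kappa\int_s^t\E m_u^2\,du\qquad(s<t).$$
Since $\E m_u^2\geq(\E m_u)^2$, it follows that $\E m_t\le1/(\kappa t)$. Taking $s=t/2$ then gives $\E m_t^2\le4/(\kappa t)^2$. Now $S_t(Q)=2m_t+|\sum_{x\in Q}\chi_t(x)|$, so by Lemma \ref{var},
\begin{equation}\label{second}
\E S_{t_r}(Q)^2\le Cr^d.
\end{equation}
This implies \eqref{late}.

An edge of length at most $\ell$ that meets a cube of side $\ell$ lies in the concentric cube of side $3\ell$. At most $m_t$ edges are formed inside the larger cube after time $t$. So $\ell^d\,\P^*(X\le\ell,T>t)\le C\ell^p/t$, which is \eqref{short}.

Let $\ell\geq1$ and $t\le t_\ell$. Cover a cube $Q'$ of side $5\ell$ by cubes of side $t^{1/(p-d/2)}$, or of side $1$ if $t\le1$. Minkowski's inequality and \eqref{second} give $\E S_t(Q')^2\le C\ell^{2d}(1+t)^{-2\mu}$. Apply \eqref{rate} to the edges of length in $(\ell,2\ell]$ that meet the central cube of side $\ell$. This gives \eqref{long} for the event $\ell<X\le2\ell$. Sum over $\ell,2\ell,4\ell,\ldots$ to finish.
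\end{proof}

\begin{proof}[Proof of Theorem \ref{noisy} (upper bounds, and part (ii))]
Both upper bounds on $\P^*(X>r)$ follow from \eqref{late} at $t=t_r$ and \eqref{long} with $\ell=r$. For the lower bound in (ii), take two points at distance at least $1$. With probability at least $c$, no pair containing either of them has cost at most $1$. So \eqref{rate}, restricted to $t\le1$, gives $\P^*(X>r)\geq cr^{d-p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{noisy}(i) (lower bounds)]
Let $r\geq1$, and recolor with $R=r/\epsilon$, where $\epsilon\le1/2$ is a small constant to be chosen. The constants $C$ below do not depend on $\epsilon$. We will show that $\Phi_{t_r}$ is small compared with $\bar N$.

Let $\rho_j:=2^{-j}r$ for $j=0,\ldots,J$, where $1\le\rho_J<2$. For $j<J$, an edge has {\dof class} $j$ if its cost lies in $(t_{\rho_j/2},t_{\rho_j}]$. It has class $J$ if its cost is at most $t_{\rho_J}$. Put
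$$\epsilon_j:=\frac{\rho_j}R=2^{-j}\epsilon,\qquad\delta:=\frac{p-3d/2}{p-d+1}\in(0,1),\qquad\ell_j:=\epsilon_j^\delta R\in[\rho_j,R].$$
Call an edge of class $j$ {\dof long} if its length exceeds $\ell_j$, and {\dof short} otherwise.

Let $L$ be the number of long edges of $M$ that meet $B_{2R}$. We have $(1-\delta)(p-d)-d/2=\delta$, so Lemma \ref{times} gives
$$\E L\le CR^d\sum_j\rho_j^{-d/2}(\rho_j/\ell_j)^{p-d}=CR^{d/2}\sum_j\epsilon_j^\delta\le C\epsilon^\delta\bar N.$$

Let $\Psi$ be the total weight of the short changed edges. A short edge of class $j$ has weight at most $\epsilon_j^\delta$, and if its weight is positive then it lies in $B_{3R}$. We count these edges by Lemma \ref{rematch}, conditionally on $\Pi,\chi,\chi'$, with $B=\Pi\cap B_{3R}$ and $n=2N$.

For $j<J$, take $a=t_{\rho_j/2}$ and $b=t_{\rho_j}$. Then $\log(b/a)$ is a constant, and \eqref{late} gives $\E S\le CR^d\rho_j^{-d/2}=C\epsilon_j^{-d/2}\bar N$. So the expected count is at most $C\bar N\log(1/\epsilon_j)$.

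For $j=J$, take $a=R^{-p}$ and $b=t_{\rho_J}\le C$, and use $\E S\le CR^d$. Since $\nu(t)\le Ct^{d/p}$ for $t\le1$, the expected number of pairs in $B$ of cost at most $R^{-p}$ is at most $C$. So the expected count is at most $C\bar N\log^2R\le C\bar N\log^2(1/\epsilon_J)$. Altogether,
$$\E\Psi\le C\bar N\sum_j\epsilon_j^\delta\log^2(1/\epsilon_j)\le C\epsilon^{\delta/2}\bar N.$$

We have $\Phi_{t_r}\le\Psi+L+L'$. By Markov's inequality and Lemma \ref{recol}(i),
$$\P(\Phi_{t_r}>\bar N/2)\le C\epsilon^{\delta/2}.$$
Fix $\epsilon$ so small that this is at most $1/4$, and that $\P(N\geq\bar N/2)\geq3/4$ whenever $R\geq1/\epsilon$. By Lemma \ref{recol}(ii), with probability at least $1/2$ we have $S_{t_r}(B_{2R})+S'_{t_r}(B_{2R})\geq\bar N/2$. Lemma \ref{recol}(i) now gives $\E S_{t_r}(B_{2R})\geq c\bar N$. Thus, for some $c_0>0$,
$$\P^*(T>t_r)\geq c_0r^{-d/2}\qquad(r\geq1).$$
This is the lower bound for $T$. Together with \eqref{short} it gives
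$$\P^*(X>\eta r)\geq(c_0-C\eta^{p-d})\,r^{-d/2},$$
and a small constant $\eta$ yields the lower bound for $X$.
\end{proof}

\section{Rounded distances}

\begin{proof}[Proof of Theorem \ref{round}]
At time $k$, the survivors in a cube of side $cr_k$ all have the same color. So $\P^*(T>k)\le Cr_k^{-d/2}$ by Lemma \ref{var}. Since $T\le k$ implies $X\le Cr_k$, and $r_{k+1}/r_k$ is bounded, the upper bound follows. In particular $M$ is perfect.

For the lower bound, fix $\epsilon>0$ and recolor with $R=r^{1+a+\epsilon}$. Condition on $\Pi,\chi,\chi'$, and on the variables $E_{xy}$ of the pairs of level less than $k$. This determines $\chi_{k-1}\le\chi'_{k-1}$, whose difference has total mass $2N$. The edges of level $k$ in $M$ and $M'$ form the stable matchings of these two colorings, for the rates $K_{xy}=\ind[xy\text{ has level }k]$.

Apply Lemma \ref{rematch} with $B=\Pi\cap B_{3R}$ and the interval $(R^{-2d},R]$. The expected number of pairs in $B$ with $E_{xy}$ outside this interval is at most $C$. So the expected number of changed edges of level $k$ in $B_{3R}$ is at most $C\bar N\log^2R$.

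Edges of length at most $r$ occupy at most $r^{a+o(1)}$ levels. Each has weight at most $r/R$, and lies in $B_{3R}$ if its weight is positive. The changed ones therefore have expected total weight at most
$$\bar N\,r^{1+a+o(1)}/R=o(\bar N).$$
By Lemma \ref{recol}(iii),
$$\E^*[X;X>r]\geq c\,r^{-(1+a+\epsilon)(d/2-1)}$$
for large $r$. If $\E^*X^\beta<\infty$ with $\beta\geq1$, the left side is at most $Cr^{1-\beta}$. Letting $r\to\infty$ and then $\epsilon\to0$ gives $\beta\le1+(1+a)(d/2-1)$, as required.
\end{proof}

\section{Euclidean stable marriage}

In this section we prove Theorem \ref{exact}. We take Euclidean costs in the Poisson case, with $d\geq3$, and write $\alpha(t):=\P^*(X>t)$. Both parts are proved by contradiction from the assumption
\begin{equation}\label{assume}
\alpha(t)\le C(1+t)^{D-d}\qquad(t\geq0),
\end{equation}
for a suitable $D\in(0,1)$. Constants may depend on $D$. Note that \eqref{assume} follows from $\E^*X^{d-D}<\infty$, and that it implies
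\begin{equation}\label{mean}
\E^*[X;X>r]\le Cr^{1+D-d}.
\end{equation}

Call a function of the configuration {\dof increasing} if it does not decrease when a red point is added or a blue point is deleted. We use two standard facts about Poisson processes \cite{lp}. The Harris inequality states that an increasing and a decreasing square-integrable function are negatively correlated. The Mecke formula states that the expected sum over tuples of distinct points equals the integral, over tuples of locations, of the expectation with those points added.

Define
$$U_t^+:=\big\{x\in\R^d:\ |x-b|>\min\{t,T(b)\}\text{ for every blue }b\big\},$$
and define $U_t^-$ with the colors exchanged. By Lemma \ref{basic}(iii), a red point inserted at $x$ survives at time $t$ exactly when $x\in U_t^+$, up to a null set. So $\P(x\in U_t^\pm)=\alpha(t)$. By Lemma \ref{basic}(iv), the set $U_t^+$ is increasing and $U_t^-$ is decreasing. For a tuple $\mathbf x=(x_1,\ldots,x_j)$, put
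$$f_t(\mathbf x):=\P(x_1,\ldots,x_j\in U_t^+).$$

Inserting or deleting points that survive at time $t$ does not affect the edges of length at most $t$. Hence, by the Mecke formula, $f_t$ is the correlation function of the red survivors. If we also apply the Harris inequality, we get for $h\geq0$
\begin{equation}\label{product}
\E\sum h(\mathbf x,\mathbf b)\le\int h(\mathbf x,\mathbf b)\,f_t(\mathbf x)f_t(\mathbf b)\,d\mathbf x\,d\mathbf b,
\end{equation}
where the sum is over tuples $\mathbf x$ of distinct red survivors and $\mathbf b$ of distinct blue survivors at time $t$.

The next lemma says that the survivors cannot cluster much, because a large cluster would last too long.

\begin{lemma}[Clusters]\label{moments}
Assume \eqref{assume}. Let $q<d/D$ be a positive integer, and let $B$ be a ball of radius at most a constant multiple of $1+t$. Then
$$\int_{B^q}f_t=\E\vol(U_t^+\cap B)^q\le C(1+t)^{qD}.$$
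\end{lemma}

\begin{proof}
By covering, we may assume that the radius is $1+t$. Let $Y$ be the number of red survivors in $B$ at time $t$. The integral is the $q$th factorial moment of $Y$, so it suffices to bound $\E Y^q$.

For $s\geq1+t$, let $G$ be the number of blue points $b$ within distance $s$ of $B$ such that $T(b)\geq\max\{t,\operatorname{dist}(b,B)\}$. By \eqref{assume}, $\E G\le C_1s^D$ for some constant $C_1$. At least $Y-G$ red points of $B$ survive at time $s$. The event $\ev:=\{Y\geq2C_1s^D\}$ is increasing, while $G$ is decreasing. So
$$C_1s^D\,\P(\ev)\le\E[Y-G;\ev]\le\alpha(s)\vol(B).$$
Thus $\P(Y\geq2C_1s^D)\le C((1+t)/s)^d$ for all $s\geq1+t$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}(ii)]
Let $d=3$, and assume \eqref{assume} with $1/3<D<3/4$. Recolor, and put $r:=R^{2/5}$. Both matchings are perfect. Express $\sum\phi\chi'-\sum\phi\chi=2N$ as a sum over edges, indexed by their red ends. The recolored points contribute at most $N$, so
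\begin{equation}\label{flux}
N\le\sum_x\big|\phi(M(x))-\phi(M'(x))\big|,
\end{equation}
where $x$ runs over the points that are red under $\chi$. For these points $T(x)\le T'(x)$. We will show that the right side is $o(\bar N)=o(R^{3/2})$ in probability, which is a contradiction.

By Lemma \ref{basic}(iv), for each $s$ at most $2N$ of these points satisfy $T(x)\le s<T'(x)$. So the terms with $T'(x)>r$ contribute at most $W_r+W_r'+2Nr/R$. By \eqref{W} and \eqref{mean}, $\E W_r\le CR^2r^{D-2}$, which is $o(R^{3/2})$ because $D<3/4$. Lemma \ref{recol}(i) deals with $W_r'$.

Divide the other terms into classes according to $t\le1+T'(x)<2t$, where $t=1,2,4,\ldots$ and $t\le1+r$. Fix a small $\epsilon>0$ and put $h:=t^2R^{\epsilon-1}$. For large $R$ we have $h<1$.

Integrating over $s\in[0,2t]$ shows that the differences $T'(x)-T(x)$ in one class sum to at most $4Nt$. So at most $4Nt/h$ of them exceed $h$. Each term of \eqref{flux} in the class is at most $4t/R$, so these points contribute at most $16NR^{-\epsilon}$. The sum over the classes is $o(N)$.

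Finally, suppose that $T'(x)-T(x)\le h$ and that the term is not zero. Put $b:=M(x)$ and $b':=M'(x)$. These are distinct points, both blue under $\chi$, and $T(b')\geq T'(b')=T'(x)$. Therefore $x,b,b'$ all survive in $M$ at time $\sigma:=(t-2)^+$. Moreover $b\in B_{3R}$, and
$$|x-b|\le|x-b'|\le\min\{|x-b|+h,\,2t\}.$$
For given $b$ and $b'$, these inequalities confine $x$ to a ball of radius $2t$ and to a slab of width $Cth/|b-b'|$. The available volume is thus at most $Ct^3h/|b-b'|$. The term itself is at most $|b-b'|/R$. By \eqref{product} and Lemma \ref{moments} with $q=2$, the expected contribution of the class is at most
$$\alpha(\sigma)\,\frac{Ct^3h}R\iint_{b\in B_{3R},\,|b-b'|\le4t}f_\sigma(b,b')\,db\,db'
\le\frac{Ct^Dh}R\Big(\frac Rt\Big)^3t^{2D}=CR^{1+\epsilon}t^{3D-1}.$$
The sum over the classes is at most $CR^{1+\epsilon+2(3D-1)/5}$. Since $D<3/4$, this is $o(R^{3/2})$ for small $\epsilon$.
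\end{proof}

In higher dimensions it is not enough to count single near-ties. We will instead rule out long chains of them, using the fact that $f_t$ changes little under small shifts. Put $\gamma:=1/(2d)$.

\begin{lemma}[Shifts]\label{shifts}
Given $k$ and $A$, there is $D\in(0,\gamma/2]$, which may be taken arbitrarily small, such that \eqref{assume} implies the following for all large $r$. If $t\le r$, $j\le k$, and $|v_1|,\ldots,|v_j|\le r^{-2\gamma}$, then
$$f_t(\mathbf x)\le2f_t(\mathbf x+\mathbf v)+r^{-A}\qquad\text{for all }\mathbf x\in(\R^d)^j.$$
\end{lemma}

\begin{proof}
Choose an integer $q>2A/\gamma$, and take $D\le\gamma/2$ with $D<d/q$. Put $\epsilon:=r^{-2\gamma}$, and let $\ev$ be the increasing event that $x_1,\ldots,x_j\in U_t^+$. Fix an index $l$ and write $x=x_l$. If $\ev$ holds and $x+v_l\notin U_t^+$, then some blue point $b$ satisfies
$$0<|x-b|-\min\{t,T(b)\}\le\epsilon.$$

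First suppose that $T(b)>t$. After $b$ is deleted, $\ev$ still holds and $b\in U_t^-$. By the Mecke formula and the Harris inequality, this case has probability at most
$$C\epsilon(1+t)^{d-1}\alpha(t)\,\P(\ev)\le C\epsilon\,\P(\ev).$$

Otherwise $b$ is matched to a red point $y$ at a distance $s\le t$. Deleting both points leaves the other edges unchanged. In the resulting configuration $\ev$ holds, and by stability $y\in U_s^+$ and $b\in U_s^-$. So this case has probability at most
$$\iint\alpha(s)\,\P(\ev,\,y\in U_s^+)\,db\,dy,\qquad s=|y-b|,$$
where the integral is over $s\le t$ and $0<|x-b|-|y-b|\le\epsilon$.

Consider the range $2^i\le1+s<2^{i+1}$. For given $y$, the point $b$ is confined to a ball of radius $2^{i+1}$ and to a slab of width $C\epsilon2^i/|x-y|$. The available volume is at most $C\epsilon2^{id}/|x-y|$. Also $y$ lies within distance $C2^i$ of $x$, and $U_s^+\subseteq U^+_{2^i-1}$. Let $V_i$ be the volume of $U^+_{2^i-1}$ within that distance of $x$. Since $1/|x-y|$ is locally integrable, this range contributes at most $C\epsilon2^{iD}\,\E[1+V_i;\ev]$. By Lemma \ref{moments},
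$$\E[1+V_i;\ev]\le2r^\gamma\,\P(\ev)+r^{\gamma(1-q)}\,\E V_i^q\le2r^\gamma\,\P(\ev)+Cr^{\gamma-q\gamma/2}.$$
Summing over $2^i\le1+t$ and over $l$ gives
$$f_t(\mathbf x)-f_t(\mathbf x+\mathbf v)\le Cr^{D-\gamma}f_t(\mathbf x)+Cr^{-q\gamma/2},$$
which implies the claim for large $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exact}(i)]
Choose an integer $k$ with $(k-1)\gamma/2>3d+2$, and then $A>dk+3d+2$. Take $D<d/k$ as in Lemma \ref{shifts}, and assume \eqref{assume}. For large $r$ put
$$\epsilon:=r^{-2\gamma},\qquad\delta:=r^{-3\gamma},\qquad R:=r^{2+4\gamma}\le r^3.$$

For $\tau\in[0,r]$, a {\dof $\tau$-chain} is a sequence $z_0,\ldots,z_k$ of distinct survivors of $M$ at time $\tau$, with alternating colors, such that
\begin{equation}\label{chain}
z_0\in B_{3R}\quad\text{and}\quad\tau<|z_i-z_{i-1}|\le\tau+\delta\quad(1\le i\le k).
\end{equation}
Let $F(\mathbf z):=f_\tau(z_0,z_2,\ldots)f_\tau(z_1,z_3,\ldots)$. By \eqref{product}, the expected number of $\tau$-chains is at most twice the integral of $F$ over the set \eqref{chain}. That set has volume at most $CR^dr^{dk}$.

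Let $v_0,\ldots,v_k$ be independent and uniform in $B_\epsilon$. Lemma \ref{shifts} gives
$$F(\mathbf z)\le4\,\E F(\mathbf z+\mathbf v)+Cr^{-A}.$$
Substitute $\mathbf w=\mathbf z+\mathbf v$ in the integral. For fixed $\mathbf w$, the probability that $\mathbf w-\mathbf v$ satisfies \eqref{chain} is at most $(C\delta/\epsilon)^k$. Indeed, given $v_0,\ldots,v_{i-1}$, the vector $v_i$ must lie in a spherical shell of width $\delta$. The probability vanishes unless $w_0\in B_{4R}$ and all the $w_i$ lie within distance $C(1+\tau)$ of $w_0$. By Lemma \ref{moments}, the integral of $F$ over such $\mathbf w$ is at most $CR^dr^{(k+1)D}$. So the expected number of $\tau$-chains is at most
$$CR^d\big(r^{-k\gamma+(k+1)D}+r^{dk-A}\big)=o(r^{-2}).$$
There are at most $r^2$ multiples $\tau$ of $\delta$ in $[0,r]$. With probability tending to $1$, there is no $\tau$-chain for any of them. We work on this event.

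Now recolor. By Lemma \ref{basic}(ii), the changed edges of length at most $r$ are covered by at most $2N$ increasing paths that start at recolored points. Suppose that such a path had $k+2$ consecutive edges in $B_{3R}$ with lengths in one interval $(\tau,\tau+\delta]$. Each of the $k+1$ interior vertices is matched in $M$ by one of these edges, so they would form a $\tau$-chain.

Hence, as long as it stays in $B_{3R}$, each path has at most $k+1$ edges in each interval. Its total length is then at most $Cr^2/\delta=Cr^{-\gamma}R$. In particular it never leaves $B_{3R}$. So the changed edges of length at most $r$ have total weight at most $CNr^{-\gamma}$. Lemma \ref{recol}(iii) gives
$$\E^*[X;X>r]\geq cR^{1-d/2}=c\,r^{1-d+2/d}.$$
Since $D<2/d$, this contradicts \eqref{mean}. Therefore $\E^*X^{d-D}=\infty$.
\end{proof}

\section*{Open Problems}

\begin{mylist}
\item Does $\E^*X^{d/2}=\infty$ hold for Euclidean costs in $d\geq3$? A first step would be to reach the exponent $d-1$, which Theorem \ref{round} gives when distances are rounded to multiples of any fixed $\epsilon>0$.
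\item For $p$-noisy costs with $p>3d/2$, does $r^{d/2}\,\P^*(X>r)$ converge? Can the constant in the lower bound be taken independent of $p$ for large $p$?
\end{mylist}

\end{document}
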